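\documentclass[reqno]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{{\rm HS}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

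\title[Localization for planar quantum percolation]{Localization at almost every energy\\ for two-dimensional quantum percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the adjacency matrix of Bernoulli bond percolation on $\Z^2$. We prove that for every $p<1$ and Lebesgue almost every energy, its Green's function almost surely decays exponentially. In particular there is no absolutely continuous spectrum. No continuous randomness is added to the model. The main new ingredient is a value distribution theorem: the Green's function of a finite percolation square can be conditioned to follow the Cauchy law, with an accuracy that is an arbitrarily high power of the probability of the conditioning.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with localization in a two-dimensional medium whose random variables take only two values. The guiding idea is that the value distribution of finite-volume Green's functions can take the place of regularity of the disorder.

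In one dimension no regularity is needed. Breuer, Ryckman and Zinchenko \cite{BRZ} showed that a non-decaying perturbation built from nonconstant i.i.d.\ variables, with any distribution, removes the absolutely continuous spectrum of any CMV matrix. Their proof goes through Remling's Theorem \cite{Remling} and the value distribution theory of Breimesser and Pearson \cite{BP}. The scaling theory of \cite{AALR} predicts localization at every disorder in two dimensions as well. This was recently proved for uniformly distributed potentials \cite{OAI}, by an argument that uses the continuity of the distribution. For Bernoulli potentials, localization is known near the spectral edge \cite{DS,LLZ} and, outside certain energy intervals, at large disorder \cite{Li}.

We consider the classical two-valued model known as quantum percolation \cite{KE}. Declare each edge of $\Z^2$ open with probability $p$, independently, and let
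\[
(H\psi)(x)=\sum_{y:\ \{x,y\}\text{ is open}}\psi(y),\qquad \psi\in\ell^2(\Z^2).
\]
For $p>1/2$ there is an infinite cluster. Whether it carries extended states when $p$ is near $1$ has long been disputed in the physics literature: \cite{SG} found none, while \cite{DCA,IN,SF} report a delocalization transition at some $p<1$. On the rigorous side, $H$ has a dense set of eigenvalues with finitely supported eigenfunctions \cite{Ves}, and its density of states has a continuous part when $p>1/2$ \cite{BSV}. On regular trees, absolutely continuous spectrum is absent for slightly supercritical $p$ \cite{BO}. These results leave the planar question open.

Write $G(x,y;z)=\langle\delta_x,(H-z)^{-1}\delta_y\rangle$, and let $|x|$ be the maximum norm. Here is our main result:

\begin{theorem}\label{main}
Let $0<p<1$. For Lebesgue almost every $E\in\R$ there is $m(p,E)>0$ such that, almost surely,
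\[
\sup_{x\in\Z^2}\,e^{m(p,E)|x|}\,|G(x,0;E+i0)|<\infty .
\]
\end{theorem}

Thus the localization length is finite at almost every energy, however few edges are removed. Two spectral consequences follow at once.

\begin{corollary}\label{cor}
Let $0<p<1$. Almost surely:\\
$(i)$ $H$ has no absolutely continuous spectrum.\\
$(ii)$ For Lebesgue almost every $\lambda\in\R$, the restriction of $H+\lambda\langle\delta_0,\cdot\rangle\delta_0$ to the cyclic subspace of $\delta_0$ has a basis of exponentially decaying eigenfunctions.
\end{corollary}

\begin{proof}
By Fubini's theorem, almost surely $\psi_E=G(\cdot,0;E+i0)$ decays exponentially for almost every $E$. Since $(H-E)\psi_E=\delta_0$, we have $\|(H-E-i\eta)^{-1}\delta_0\|\le\|\psi_E\|$. Hence $\im G(0,0;E+i0)=0$, and $(i)$ follows by translation invariance. The same bound is the Simon--Wolff condition \cite{SW}, so the restriction in $(ii)$ has pure point spectrum for almost every $\lambda$. Its eigenfunctions are multiples of the $\psi_E$, and by spectral averaging its eigenvalues avoid any given null set for almost every $\lambda$.
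\end{proof}

\begin{remark}
The eigenvalues mentioned above show that Theorem~\ref{main} cannot hold at every energy. We do not prove that $H$ itself has pure point spectrum: singular continuous spectrum on the exceptional null set is not excluded. Closed edges are used as exact walls, so the proof does not cover bounded Bernoulli potentials.
\end{remark}

In order to describe the main ingredient we need some notation. For a finite graph $T$ with adjacency matrix $H_T$ and root $o$, let
\[
\tau_T(z)=\langle\delta_o,(z-H_T)^{-1}\delta_o\rangle .
\]
If $T$ is joined to the rest of a graph by a single edge $\{o,y\}$, then at energy $E$ it acts as the potential $\tau_T(E)$ at $y$. Let $\varpi$ be the Cauchy distribution $dt/\pi(1+t^2)$ on the circle $\R\cup\{\infty\}$. For a vertex $o$ on the boundary of a square with $n-1$ vertices per side, let $\tau_{n,o}$ be the function $\tau_T$ of percolation in that square.

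\begin{theorem}\label{value}
Let $1/2<p<1$. There is $C_0=C_0(p)$ with the following property. For every $K>0$, almost every $E\in(-4,4)$, all large $n$ and all $o$,
\[
\bP\bigl(\tau_{n,o}(E)\in J\bigr)\ge e^{-C_0n}\varpi(J)\quad\text{for every arc $J$ with }\varpi(J)\ge e^{-Kn}.
\]
\end{theorem}

The point is that $C_0$ does not depend on $K$. Averaging a resolvent over a Cauchy potential replaces that potential by $-i$. So a square that hangs from the infinite cluster by one edge can be made to imitate an absorber, with an error smaller than any power of the density of such squares. Our second new result, Theorem~\ref{observe}, says that these absorbers see every wave, with a loss that is a fixed power of their density. The error therefore beats the loss, and the absorbers can be treated as exact.

From there on we follow the plan of \cite{OAI}. We take from that work the Dirichlet energy of the scattering matrix between rare absorbing cells, its monotonicity under Cauchy averaging, the hierarchy of such cells, and the idea of forcing the energy to vanish by combining a first variation, a logarithmic cutoff and an analytic test function. The absorbers themselves go back to B\"uttiker \cite{But}. We prove everything we need, and no result of \cite{OAI} is assumed. The one deep theorem we quote is a Kakeya-type estimate of Zahl \cite{Zahl}.

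Section 2 reduces Theorem~\ref{main} to an estimate in one finite box. Section 3 contains the proof of Theorem~\ref{value}, and Section 4 the proof of Theorem~\ref{observe}. In Section 5 we define a conductivity at each scale, and in Section 6 we show that it tends to zero and deduce the finite box estimate.

\section{The Proof of Theorem \ref{main}}

If $p\le1/2$ all clusters are finite \cite{Grimmett}, and if $|E|>4$ then $E$ lies outside the spectrum. In both cases the theorem is immediate. From now on $1/2<p<1$ and $|E|<4$. We also take $E$ transcendental, so that $H_T-E$ is invertible for every finite graph $T$. For a set of vertices $\Omega$, $H_\Omega$ is the restriction of $H$ to $\Omega$.

The following substitute for a Wegner estimate comes from averaging in the energy.

\begin{lemma}\label{wegner}
Let $M_k$ be random Hermitian matrices of size at most $N_k$, and suppose $\sum_kN_k/(\Lambda_k\eps_k)<\infty$. Then for almost every $E$ and all large $k$,
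$\bP(\|(M_k-E)^{-1}\|>\Lambda_k)\le\eps_k$.
\end{lemma}

\begin{proof}
The integral of this probability over $E$ is at most $2N_k/\Lambda_k$. Apply Markov's inequality and the Borel--Cantelli Lemma.
\end{proof}

In particular, for almost every $E$, every positive integer $P$, all large $t$ and every square $\Omega$ with at most $t$ vertices per side,
\begin{equation}\label{weg}
\bP\bigl(\|(H_\Omega-E)^{-1}\|>t^{P+6}\bigr)\le t^{-P}.
\end{equation}

\begin{definition}
A vertex $x$ is \emph{$(R,\theta)$-regular} if every $\psi$ with $((H-E)\psi)(y)=0$ for $|y-x|<R$ satisfies $|\psi(x)|\le\theta\max_{|y-x|\le R}|\psi(y)|$.
\end{definition}

\begin{theorem}\label{box}
For almost every $E$ there are arbitrarily large $R$ such that $0$ is $(R,R^{-100})$-regular with probability at least $1-R^{-20}$.
\end{theorem}

Granting Theorem~\ref{box}, the main theorem follows by fixed-energy multiscale analysis \cite{FS,vDK}. We include the short argument.

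\begin{proof}[Proof of Theorem \ref{main}]
Let $R$ be large and $\theta\le R^{-50}$, and suppose each vertex is $(R,\theta)$-regular with probability at least $1-R^{-20}$. Put $R'=\lfloor R^{3/2}\rfloor$. Regularity at vertices more than $2R$ apart is independent. By this and \eqref{weg} with $P=34$, the following holds with probability at least $1-(R')^{-20}$. All irregular vertices with $|x|\le R'$ lie in one square $D=\{|x-x_0|\le2R\}$, and $\|(H_D-E)^{-1}\|\le(5R)^{40}$.

Let $\psi$ be a solution in $|x|<R'$. At $x\notin D$ we bound $|\psi(x)|$ by $\theta$ times a value within distance $R$. At $x\in D$ we bound it by $R^{42}$ times a value at a neighbor of $D$, and use regularity there. This gives a factor at most $1/2$ and a value within $3R+1$ of $x_0$. Start at $0$ and repeat as long as $|x|\le R'-7R$. If this never stops, then $\psi(0)=0$. Otherwise the steps of the first kind cover a distance at least $R'-13R$. So $0$ is $(R',\theta^{R'/R-13})$-regular.

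Start from a large $R_0$ given by Theorem~\ref{box}, and let $R_{k+1}=\lfloor R_k^{3/2}\rfloor$. Since $\prod_k(1-13R_k/R_{k+1})\ge1/2$, induction shows that each vertex is $(R_k,e^{-\mu R_k})$-regular with probability at least $1-R_k^{-20}$, where $\mu=50R_0^{-1}\log R_0$. Almost surely this regularity holds for all large $k$ and all $|x|\le4R_{k+1}$.

Now let $\psi=G(\cdot,0;E+i0)$, which is a solution away from $0$. The set of $E$ where $|\psi(x)|>t$ has measure at most $C/t$. So for almost every $E$, almost surely $|\psi(x)|\le C(1+|x|)^3$. If $2R_k\le|x|<2R_{k+1}$, we may use regularity $\lfloor|x|/R_k\rfloor$ times, and we get $|\psi(x)|\le C|x|^3e^{-\mu|x|/2}$.
\end{proof}

\section{Value Distribution in Percolation Squares}

In this section we prove Theorem~\ref{value}, together with a companion statement. It involves events that do not depend on the energy.

\begin{proposition}\label{diffuse}
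Let $K>0$. Almost every point of $(-4,4)$ lies in an open interval $I$ for which there are $K^*$ and events $\cW_{n,o}$ for percolation in the square, such that $\bP(\cW_{n,o})\ge e^{-C_0n}$ for large $n$ and the following holds. For almost every $E\in I$, all large $n$ and all $o$,
\[
\sup_{t\in\R}\bP\bigl(|\tau_{n,o}(E)-t|\le e^{-K^*n}\mid\cW_{n,o}\bigr)\le e^{-Kn}.
\]
\end{proposition}

We will use the polynomial case of the main estimate in \cite[\S1.4]{Zahl}.

\begin{theorem}[Zahl]\label{zahl}
Fix $D\ge1$, a bounded set $\mathcal F$ of real polynomials of degree at most $D$, and $\eps'>0$. Let $\delta$ be sufficiently small. Suppose that $F\subset\mathcal F$ has at most $\rho/\delta$ elements in each ball of radius $\rho\ge\delta$ in $C^D[0,1]$. Then
\[
\int_0^1\!\!\int_\R\#\{f\in F:|f(t)-y|\le\delta\}^{1+1/D}\,dy\,dt\le\delta^{-\eps'}\,\delta\,\#F .
\]
\end{theorem}

\subsection{Words and teeth}

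Let $\Theta(x)=1/(z-x)$. If a new root is joined by single edges to the roots of disjoint graphs $T_i$, the resulting graph has $\tau=\Theta(\sum_i\tau_{T_i})$.

Fix $w\ge2$, and let $a_t$ be the function $\tau$ of the full rectangle with $w\times t$ vertices, rooted at a corner. A \emph{word} is a horizontal path, rooted at its left end and divided into groups of $w$ vertices. Above each group stands such a rectangle, whose root is joined to the last vertex of the group. Suppose further graphs, whose functions $\tau$ add up to $x$, are joined to the right end of the path. Then the whole graph has $\tau=g(x)$, where $g$ is the composition of the maps $x\mapsto\Theta^w(x+a_t)$ over the groups. We identify the word with the M\"obius map $g$, so that concatenation is composition.

\begin{lemma}\label{words}
For almost every $E\in(-4,4)$ there is $w$ such that, at $z=E$, the words with three groups are dense in ${\rm PSL}(2,\R)$.
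\end{lemma}

\begin{proof}
We first use a value distribution argument, as in \cite{BP,BRZ}. As $t\to\infty$, $a_t$ converges in the upper half-plane to the function $a_\infty$ of a half-strip. Its spectral measure is the convolution of the semicircle law with the spectral measure of a path. So it has positive density on $|E|<2+2\cos(\pi/(w+1))$.

Suppose that on a set $Y$ of positive measure in this interval, all $a_t(E)$ avoid a closed interval $J$. Let $\omega_z$ be harmonic measure in the upper half-plane. The bounded harmonic function $\omega_{-a_t(z)}(-J)$ has boundary value zero almost everywhere on $Y$, so it is at most $1-\omega_z(Y)$. The same then holds for $a_\infty$. Letting $z$ tend to a typical point of $Y$ contradicts $\im a_\infty\ne0$. Hence $\{a_t(E)\}$ is dense in $\R$ for almost every such $E$.

Since $E$ is transcendental, $\Theta^w$ is not affine, so $\Theta^w(x)=\alpha-\beta/(x-\gamma)$ with $\beta>0$. The closure of the words with three groups thus contains all maps
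\[
x\mapsto\Theta^w\Bigl(t_1-\frac{\beta}{t_2-\beta/(x+t_3)}\Bigr),\qquad t_1,t_2,t_3\in\R .
\]
The argument of $\Theta^w$ runs over all non-affine elements of ${\rm PSL}(2,\R)$.
\end{proof}

A \emph{tooth} is a percolation configuration in $[0,2m]\times[0,m]$, rooted at the origin. Its \emph{type} is the vector of moments $\mu_l=\langle\delta_0,H^l\delta_0\rangle$, $l\le4m$. The next lemma says that teeth have much more entropy than they cost.

\begin{lemma}\label{teeth}
There are $\beta_m\to\infty$ and, for large $m$, sets $\cA_m$ of teeth with $\bP(\cA_m)\ge(p/2)^m$, such that the teeth in $\cA_m$ of any one type have probability at most $e^{-\beta_mm}$.
\end{lemma}

\begin{proof}
Fix $Q$ and divide the rectangle into $Q$ disjoint horizontal strips of about equal height. Let $\cA_m$ be the event that the left side is open and each strip has an open left-right crossing. By the RSW theorem and Harris's inequality \cite{Grimmett}, $\bP(\cA_m)\ge c(Q)p^m$ for large $m$.

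Let $S_j$ be the set of vertices at distance $j$ from the root in the open graph. Reveal the edges that touch $S_0,\dots,S_{j-1}$; this determines $S_j$. Let $E_j$ be the set of unrevealed edges touching $S_j$. As the lattice is bipartite, they lead out of $S_0\cup\dots\cup S_j$. If $N(x)$ is the number of geodesics from the root to $x\in S_j$, then
\[
\mu_{2j+2}=\text{(revealed quantity)}+\sum_y\Bigl(\sum_{x\in S_j:\ \{x,y\}\in E_j\text{ open}}N(x)\Bigr)^2 .
\]
This increases strictly with each edge of $E_j$, so its level sets are antichains. By the LYM inequality each has conditional probability at most $C(p)|E_j|^{-1/2}$.

On $\cA_m$ each crossing starts at distance at most $m$ from the root and ends at distance at least $2m$. So $|E_j|\ge Q$ for $m\le j<2m$, and each type has probability at most $(C(p)Q^{-1/2})^m$. Now let $Q$ grow slowly with $m$.
\end{proof}

\subsection{Chains}

By Boole's identity, $\{E:|\tau_T(E)|>b\}$ has measure $2/b$ for each rooted graph $T$. Hence, by Fatou's Lemma, for almost every $E_0$ there is $b$ such that $\bP(|\tau(E_0)|<b\mid\cA_m)\ge1/2$ for infinitely many $m$.

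Fix such an $E_0$ for which Lemma~\ref{words} also holds. We can choose finitely many words with three groups, and a disc $\cD$ about $E_0$, with the following properties. Each is an open condition, and the last two concern real $z\in\cD$.
\begin{enumerate}
\item[(W1)] For $z\in\cD$, a word $g_0$ maps $|x|\le b+2$ into $|x|\le1/2$, with $\lambda_0\le|g_0'|\le1/2$ there for some $\lambda_0>0$. For real $z$ it is not affine.
\item[(W2)] Every interval in $[-1,1]$ of length less than $1/10$ is mapped into $[-1,1]$ by one of the words, with derivative between $2$ and $4$.
\item[(W3)] For every interval in $[-1,1]$ of length at least $1/10$, its images under two of the words cover the circle.
\end{enumerate}

Let $m$ be a large member of the sequence above. Keep only the teeth in $\cA_m$ with $|\tau(E_0)|<b$, and sort their types dyadically by probability. There are $O(m^2)$ dyadic classes. So we find $k$ types, each with probability in some range $[\pi_0,2\pi_0]$, where $k\pi_0\ge(p/3)^m$. We use only these teeth. By Lemma~\ref{teeth}, $m^{-1}\log k$ is as large as we wish; in particular $k^{-1}\le\lambda_0^m$. Let $\nu$ be the law obtained by choosing one of the $k$ types uniformly and then a tooth of that type according to $\bP$. Then
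\begin{equation}\label{cost}
\bP(\sigma)\ge(p/3)^m\nu(\sigma)\quad\text{for each tooth }\sigma .
\end{equation}
Shrink $\cD$ so that $|\tau_\sigma|<b$ on $\cD$ for all these teeth.

Let $\Psi=g_0^m$. For real $z$, $g_0$ is hyperbolic and does not fix $\infty$, so $\Psi$ is not affine. The path of $\Psi$ has $3wm$ vertices. Thus there is room to hang a tooth below it, with its root joined to the right end of the path. The \emph{chain} of $\sigma=(\sigma_1,\dots,\sigma_N)$ is the concatenation of $N$ copies of $\Psi$ with these teeth. Its function $\tau$ is
\[
f_\sigma=\Psi\bigl(\tau_{\sigma_1}+f_{(\sigma_2,\dots,\sigma_N)}\bigr),\qquad f_\emptyset=0,
\]
and $|f_\sigma|\le1/2$ on $\cD$.

\begin{lemma}\label{separation}
There are an interval $I\ni E_0$ with $\overline I\subset\cD$, and $j_0\ge1$, $c>0$, with the following property. Let $\sigma,\sigma'$ have equal length and the same first $i$ entries, and let $\sigma_{i+1},\sigma'_{i+1}$ have different types. Then
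\[
|f_\sigma(E)-f_{\sigma'}(E)|\ge ck^{-i}|q(E)|,\qquad E\in I,
\]
for some monic polynomial $q$ of degree at most $j_0$.
\end{lemma}

\begin{proof}
The difference quotients of $\Psi$ on $|x|\le b+2$ have modulus at least $\lambda_0^m\ge1/k$. So it suffices to bound from below the functions
\[
\Delta=\tau_\alpha+f_u-\tau_{\alpha'}-f_{u'},
\]
where $\alpha,\alpha'$ have different types and $u,u'$ have equal length. Allow infinite $u,u'$ as well. By (W1), these $\Delta$ then form a compact family of analytic functions on $\cD$.

No $\Delta$ vanishes identically. Indeed, off the real axis $f_u$ is the function $\tau$ of the finite or infinite chain, so $\Delta$ continues analytically to $z=\infty$. The chains of $u$ and $u'$ agree within distance $3wm-1$ of the root, so their moments agree up to order $4m$. Those of $\alpha$ and $\alpha'$ do not.

By compactness and Hurwitz's theorem, each $\Delta$ has at most $j_0$ zeros in a fixed smaller disc. Its quotient by the monic polynomial with these zeros is uniformly bounded below on a still smaller disc.
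\end{proof}

We will fit chains into the square of Theorem~\ref{value}. Put $N=\lfloor n/(C_*m)\rfloor$ and $B=e^{\eps n}$. The large constant $C_*$ and the small constant $\eps$ are chosen below. They depend on $p$ and on the words, but not on $m$. Therefore, by taking $m$ large, we can arrange that
\begin{equation}\label{rich}
(k/2)^N\ge e^{K'n}\quad\text{for large $n$, with $K'$ as large as we wish.}
\end{equation}
Other constants in this section may depend on $m$.

\begin{lemma}\label{kakeya}
Let $\sigma_1,\dots,\sigma_N$ be independent with law $\nu$. For almost every $E\in I$ and all large $n$, there is a random variable $\tilde f$ with $|\tilde f-f_\sigma(E)|\le2k^{-N}$ whose law dominates a measure of mass $1/2$ on $[-1,1]$ with density at most $B$.
\end{lemma}

\begin{proof}
Divide $I$ into equal intervals of length $h$ comparable to $B^{-1/(j_0+1)}$, and let $\delta=c\,4^{-j_0-1}h^{j_0}k^{-N}$. On each interval replace $f_\sigma$ by its Taylor polynomial of degree $D$. Here $D$ is independent of $n$ and so large that the error is at most $\delta$. After rescaling to $[0,1]$, these polynomials lie in a fixed bounded set. Let $\tilde f$ be the value of the polynomial plus an independent variable uniform on $[-\delta,\delta]$, and let $\varrho_E$ be its density.

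We may sample $\sigma$ in two steps. First choose a representative tooth for each position and each type, and then choose the sequence of types uniformly. Fix the representatives, which leaves a set $F$ of $k^N$ polynomials. A monic polynomial of degree at most $j_0$ reaches modulus $(h/4)^{j_0}$ on any interval of length $h$. So by Lemma~\ref{separation}, two elements of $F$ whose sequences first differ at position $i+1$ are at least $2\delta k^{N-i}$ apart in the supremum norm. Hence $F$ satisfies the hypothesis of Theorem~\ref{zahl}.

The conditional density of $\tilde f$ is $(2\delta k^N)^{-1}$ times the counting function in that theorem. Averaging over the representatives and using convexity, we get
\[
\int_I\int\varrho_E^{1+1/D}\,dy\,dE\le C\delta^{-\eps'}(\delta k^N)^{-1/D}.
\]
So the integral over $I$ of the mass of $\{\varrho_E>B\}$ is at most $C\delta^{-\eps'}(Bh^{j_0})^{-1/D}$. For small $\eps'$ this decays exponentially in $n$, and the Borel--Cantelli Lemma applies.
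\end{proof}

\begin{proof}[Proof of Theorem \ref{value}]
It suffices to treat almost every $E\in I$, since countably many such intervals cover almost all of $(-4,4)$.

We first smooth the distribution. Concatenate four copies of $\Psi$, and hang below the right end of each an independent chain, rotated to point downward. For large $m$ a chain is less than $3m$ wide, so these do not overlap. The resulting graph has $\tau=Y_4$, where $Y_0=0$ and $Y_i=\Psi(Y_{i-1}+f^{(i)})$. Replace the $f^{(i)}$ by the variables of Lemma~\ref{kakeya}; this changes $Y_4$ by $O(k^{-N})$. Let $\varrho$ be the dominated density in that lemma. Then the law of the new $Y_i$ dominates the density $v_i$, where $v_1=\Psi_*\varrho$ and $v_i=\Psi_*(v_{i-1}*\varrho)$.

We have $\|\varrho\|_2+\|v_1\|_2\le CB$, so the Fourier transform of $v_1*\varrho$ has $L^1$ norm at most $CB^2$. Since $\Psi''\ne0$ on $[-2,2]$, van der Corput's lemma gives
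\[
|\hat v_2(\xi)|\le CB^2(1+|\xi|)^{-1/2}.
\]
Thus $v_2*\varrho$, and with it $v_3$, has $H^{1/2}$ norm at most $CB^3$. By the Cauchy--Schwarz inequality $v_3*\varrho$, and with it $v_4$, has $C^{1/2}$ norm at most $CB^4$. As $v_4$ has mass $1/16$ on $[-1/2,1/2]$, it is at least $1/32$ on an interval of length $cB^{-8}$.

Next we spread this interval over the circle. At most $12\eps n+C$ words from (W2), placed on the left, expand it to length $1/10$, with derivative at most $CB^{16}$. Then we add one of two words from (W3). We obtain two designs with this property: for each arc $J$ with $\varpi(J)\ge CB^{16}k^{-N}$, one of them has $\tau\in J$ with probability at least $cB^{-16}\varpi(J)$. Here the teeth are sampled from $\nu$.

It remains to realize the designs in percolation. For $C_*$ large and $\eps$ small, each fits in the central square of side $n/2$. Join its root to $o$ by a path of at most $5n$ vertices, which runs left to the boundary and then along it. This composes $\tau$ with a power of $\Theta$, which distorts $\varpi$ by at most $C^n$ with an absolute $C$.

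Now prescribe all edges touching this graph, except those inside the teeth. Apart from the $20n$ or fewer edges touching the connecting path, their number is at most $C'(mN+\eps n)+O(1)$, where $C'$ depends only on the words. By \eqref{cost}, for $C_*$ large and $\eps$ small, each choice of the teeth then occurs with at least $e^{-n}\min(p,1-p)^{20n}$ times its $\nu$-probability. Taking also $\eps\le1/32$, and using \eqref{rich}, we get the theorem with a $C_0$ that depends only on $p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{diffuse}]
Let $\cW_{n,o}$ be the event that the square contains a single chain of length $N$, in a fixed position, joined to $o$ and otherwise isolated as above. Then $\bP(\cW_{n,o})\ge e^{-C_0n}$. Given this event the teeth are independent, and each type has probability at most $2/k$.

There are at most $e^{Cn}$ pairs $\sigma,\sigma'$ as in Lemma~\ref{separation}. For each, the set of $E\in I$ with $|f_\sigma-f_{\sigma'}|\le t$ has measure at most $C(k^Nt)^{1/j_0}$. By the Borel--Cantelli Lemma there is $K^*$ such that, for almost every $E$ and large $n$, all these pairs give values of $\tau_{n,o}$ more than $2e^{-K^*n}$ apart. Once representatives are fixed, an interval of this length therefore admits at most one sequence of types. Its probability is at most $(2/k)^N$, and \eqref{rich} finishes the proof.
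\end{proof}

\section{Observability}

From now on $n$ is a power of $2$. Removing from $\Z^2$ the vertices with a coordinate in $n\Z$ leaves disjoint squares, which we call \emph{$n$-cells}. No edge touches two cells. A cell is \emph{isolated} if no open edge leaves it, and \emph{sealed} if exactly one does. In the second case, if this edge is $\{o,y\}$ with $o$ in the cell, we call $o$ the root and $y$ the \emph{base}.

A \emph{marking rule} marks each sealed cell independently, with a probability that depends on its root and its interior edges. We require that, given the edges leaving it, a sealed cell is marked with probability $e^{-C_0n}$. The rule may depend on $E$.

Let $L$ be a multiple of $n$. A \emph{block} $B$ is a translate of $[0,L)^2$ by a vector in $L\Z^2$. Let $\Omega_t$ be the square of vertices within distance $t$ of the closure of $B$, and put $B^*=\Omega_{3L}$. We say $B$ is \emph{$\Lambda$-observable} if $|\psi|\le\Lambda$ on $\Omega_L$ whenever $|(H-E)\psi|\le1$ in the interior of $B^*$ and $|\psi|\le1$ at the bases of the marked cells in $B^*$.

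\begin{theorem}\label{observe}
There is an integer $C_1=C_1(p)$, and for almost every $E$ an integer $C_2=C_2(p,E)$, with the following property. With $L=2^{C_1n}$ and $\Lambda=2^{C_2n}$, a block is $\Lambda$-observable with probability tending to $1$ as $n\to\infty$, uniformly over marking rules.
\end{theorem}

The idea is that there are many more marked cells than solutions. The difficulty is that the solutions depend on where the cells are. The next lemma handles this by passing to a second configuration, in which the cells are a random sample. Its proof is the $\eps$-net argument of \cite{HW}.

\begin{lemma}\label{net}
Fix $\Omega=\Omega_t$ with $t\le3L$. Let $H'$ be the adjacency matrix of a second random configuration, and let $T\subset\Omega$ be determined by $H'$. Let $U\subset\Omega$ be a random set containing the endpoints of all edges of $\Omega$ on which the two configurations differ. Suppose that
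\[
\bP(U\cap S=\emptyset\mid H')\le e^{-s|S|}\quad\text{for all }S\subset T .
\]
Then, for large $L$, the following has probability at least $1-L^{-2}$. For every $Z\subset\Omega$ there is a set $S$ with $|S|\le20s^{-1}(|Z|+1)\log L$ such that
\[
|\psi|\le L^4\|(H'_\Omega-E)^{-1}\|\quad\text{on }T\setminus(Z\cup S)
\]
whenever $|(H_\Omega-E)\psi|\le1$ on $\Omega\setminus Z$ and $|\psi|\le1$ on $U\setminus Z$.
\end{lemma}

\begin{proof}
Let $G'=(H'_\Omega-E)^{-1}$, and let $Z_1$ consist of $Z$ and its neighbors. Off $Z_1$ we have $|(H'_\Omega-E)\psi|\le5$. So $\psi$ is uniformly within $CL\|G'\|$ of an element of $\mathcal V={\rm span}\{G'\delta_z:z\in Z_1\}$, a space of dimension at most $5|Z|$.

For $P\subset\Omega$ with $|P|\le5|Z|$, let $S(Z,P)$ be the set of $x\in T\setminus Z$ such that evaluation at $x$, as a functional on $\mathcal V$, is not a combination of the evaluations at $P$ with coefficients in $[-1,1]$. This set is determined by $H'$. There are at most $L^{18z}$ pairs $(Z,P)$ with $|Z|=z$. So with probability at least $1-L^{-2}$, every $S(Z,P)$ that misses $U$ has at most $20s^{-1}(|Z|+1)\log L$ elements.

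Given $Z$, choose $P\subset U\setminus Z$ so that its evaluations are a basis of maximal volume for the span of the evaluations at $U\setminus Z$. By Cramer's rule $S=S(Z,P)$ misses $U$. On $T\setminus(Z\cup S)$, elements of $\mathcal V$ are at most $|P|\le CL^2$ times their maximum on $P$. The bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{observe}]
The constant $C_1$ is fixed in Step 4. Apply Proposition~\ref{diffuse} with $K=10C_1$, and let $E$ be a typical point of one of its intervals. A \emph{$\cW$-cell} is a sealed cell with root $o$ whose interior lies in $\cW_{n,o}$. Below, $\Omega$ ranges over the squares $\Omega_t$ with $t\in n\Z\cap[L,3L]$, and only cells inside $\Omega$ are considered.

\emph{Step 1: three configurations.} We define three choices of $(H',U,T)$ for Lemma~\ref{net}.

(a) Replace the interior of each marked cell by an independent sample of $\bP(\,\cdot\mid\cW_{n,o})$. Let $U$ consist of the marked cells and their bases, and let $T$ be the set of bases of the $\cW$-cells of $H'$. By Bayes' rule, given $H'$, each such cell was marked with probability at least $e^{-C_0n}/2$.

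(b) Close all edges touching an isolated cell or a $\cW$-cell. Let $U$ consist of these cells and the bases of the $\cW$-cells. Let $T$ be the set of vertices outside these cells that are adjacent to them in $\Z^2$. Given $H'$, each of these cells was a $\cW$-cell with any prescribed base with probability at least $p(1-p)^{4n}e^{-C_0n}$.

(c) Resample the edges touching each isolated cell, conditioned on the cell not being isolated. The set of isolated cells is then independent of $H'$. Let $U$ consist of these cells and their neighbors in $\Z^2$, and let $T=\Omega\setminus n\Z^2$.

In each case the cells are conditionally independent given $H'$. So Lemma~\ref{net} applies with $s\ge e^{-Cn}$, where $C$ depends only on $p$.

\emph{Step 2: resolvent bounds.} The laws of $H$, of the configurations (b) and (c), and of the new interiors in (a) depend neither on $E$ nor on the marking rule. By Lemma~\ref{wegner}, with probability $1-o(1)$ the resolvents of $H_\Omega$, of $H'_\Omega$ in (b) and (c), and of all old and new cell interiors have norm at most $L^{10}$.

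The law of configuration (a) does depend on $E$, so it needs a separate argument. Let $y_i$ be the bases of the marked cells, let $\tau_i,\tau_i'$ be the old and new values of $\tau$, and let $G'=(H'_\Omega-E)^{-1}$. Put $\epsilon=e^{-K^*n}$. Either $G'(y_i,y_i)=0$, or $G'(y_i,y_i)=1/(\tau_i'-t)$ with $t$ independent of $\tau'_i$. So $|G'(y_i,y_i)|\le1/\epsilon$, except with probability $e^{-Kn}$. Now resample the $i$th new interior, obtaining $\tau_i''$ and $G''$. The rank one formula gives
\[
G'(y_i,y_j)^2=\bigl(G'(y_j,y_j)-G''(y_j,y_j)\bigr)\Bigl(G'(y_i,y_i)+\frac1{\tau_i''-\tau_i'}\Bigr).
\]
So $|G'(y_i,y_j)|\le2/\epsilon$, except with probability $4e^{-Kn}$. By the choice of $K$, this bound holds for all $i,j,\Omega$ with probability $1-o(1)$.

Let $G=(H_\Omega-E)^{-1}$, and let $D$ be the potential $\sum_i(\tau_i'-\tau_i)\delta_{y_i}$. Outside the marked cells we have $G'=G-GDG+GDG'DG$. Together with the bounds on the cell interiors, this gives $\|G'\|\le e^{Cn}$ with $C=C(p,E)$.

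\emph{Step 3: one round.} We claim there are $C_3=C_3(p)$ and $\Lambda_1=e^{C(p,E)n}$ such that the following holds with probability $1-o(1)$. For all $\Omega$ and $Z\subset\Omega$ there is $Z'$ with $|Z'|\le e^{C_3n}(|Z|+1)$ and
\[
|\psi|\le\Lambda_1\quad\text{on }\Omega\setminus Z'
\]
whenever $|(H_\Omega-E)\psi|\le1$ off $Z$ and $|\psi|\le1$ at the bases of the marked cells.

To see this, apply Lemma~\ref{net} to (a), (b) and (c) in turn, rescaling $\psi$ each time. Before each application, add to the exceptional set all cells that meet it or are adjacent to it. In any other cell that is sealed or isolated, $\psi$ is controlled through the resolvent of the cell by the value at the base, if there is one. The set $T$ of (a) contains the bases of all $\cW$-cells of $H$. The set $T$ of (b) contains the neighbors of all isolated cells. So each application supplies the hypothesis of the next. Finally, since $E\ne0$, the equation controls $\psi$ on $n\Z^2$ by its neighboring values. For large $n$ the factors $\log L=O(n)$ do not affect $C_3$.

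\emph{Step 4: two rounds.} Choose $C_1$ so that $L\ge e^{3C_3n}$. Apply Step 3 in $B^*$ with $Z$ its boundary, so that $|Z'|\le CLe^{C_3n}$. For some $t\in n\Z\cap[2L,3L)$, the layer of vertices just outside $\Omega_t$ contains at most $Cne^{C_3n}$ points of $Z'$. Apply Step 3 again in $\Omega_t$, with $Z$ the set of their neighbors. The new exceptional set has at most $Cne^{2C_3n}<L/n$ points. So it misses the layer just outside $\Omega_{t'}$ for some $t'\in n\Z\cap[L,2L)$. Thus $|(H_{\Omega_{t'}}-E)\psi|\le C\Lambda_1^2$ on all of $\Omega_{t'}$, and the resolvent bound finishes the proof.
\end{proof}

\section{Networks and Their Conductivity}

Fix an energy for which Theorem~\ref{value} holds for all $K$, and for which Theorem~\ref{observe} and \eqref{weg} hold. With $L$ and $\Lambda$ as in Theorem~\ref{observe}, put
\[
\ell=\ell_n=L^4\Lambda^2,\qquad r=\ell^{10},\qquad n'=\kappa n,\qquad\cN=\ell_{n'}^{20}.
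\]
Here $\kappa\ge2$ is a power of $2$, so large that an $n'$-cell is sealed with probability at most $\ell^{-40}$ for large $n$. All these lengths are powers of $2$, and none depends on $K$. We now choose $K$ so that
\begin{equation}\label{K}
e^{-Kn}\le\cN^{-50}.
\end{equation}

Divide the line into $\lfloor e^{Kn}\rfloor$ intervals $J$ of equal Cauchy measure. Mark a sealed $n$-cell whose value $\tau$ lies in $J$ with probability $e^{-C_0n}\varpi(J)/\bP(\tau_{n,o}\in J)$. By Theorem~\ref{value} this is a marking rule. Given that a cell is marked, the distribution function of $\tau$ is uniformly within $2e^{-Kn}$ of the Cauchy one. We use this rule for every large $n$, with independent coins.

\subsection{Ports}

We work in the torus $(\Z/\cN\Z)^2$, or in a square of side at most $\cN$ with corners in $n\Z^2$. In the \emph{$n$-network}, the \emph{ports} are the marked $n$-cells. In the \emph{mixed network} on the torus, the ports are the marked $n'$-cells and those marked $n$-cells that lie in no sealed $n'$-cell. The ports are disjoint, and the base $y_a$ of each port $a$ lies in the set $V$ of vertices outside all ports. We place a port at its base when we speak of its location.

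A port is either \emph{open}, or \emph{closed} with a real value $t_a$. Put
\[
A=H_V-E+\sum_{a\text{ closed}}t_a\delta_{y_a}-i\sum_{a\text{ open}}\delta_{y_a},\qquad G=A^{-1},
\]
where $\delta_y$ also denotes the projection onto $\delta_y$. Closing $a$ with its \emph{true value} $t_a=\tau_a(E)$ restores the cell. If all closed ports have their true values, then $A$ is invertible. Indeed, a vector in its kernel vanishes at the open ports, and so extends to an eigenvector of a finite graph. Consequently $A$ is almost surely invertible when some of the values are independent Cauchy variables instead.

Since $G-G^*=G^*(A^*-A)G$, we have
\begin{equation}\label{ward}
\im G(y,y)=\sum_{a\text{ open}}|G(y_a,y)|^2 .
\end{equation}
The matrix form of this identity says that the symmetric matrix
\[
S_{ab}=\delta_{ab}+2iG(y_a,y_b),\qquad a,b\text{ open},
\]
is unitary. Suppose we close a set $M$ of ports and keep the remaining set $\mathcal R$ open. By the resolvent identity the new matrix is
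\begin{equation}\label{close}
S(u)=S_{\mathcal{RR}}+S_{\mathcal RM}\,u\,(1-S_{MM}u)^{-1}S_{M\mathcal R},\qquad u={\rm diag}\Bigl(\frac{t_a+i}{t_a-i}\Bigr).
\end{equation}
Cauchy values $t_a$ correspond to uniformly distributed phases $u_a$. On the open polydisc, $S(u)$ is an analytic function whose values are contractions.

For real functions on the open ports, define
\[
\cQ(f,g)=\tfrac12\sum_{a,b}|S_{ab}|^2(f_a-f_b)(g_a-g_b),\qquad\cQ(f)=\cQ(f,f).
\]
A function on the vertices is evaluated at the bases. The next lemma is the monotonicity principle used in \cite{OAI}.

\begin{lemma}\label{monotone}
Closing a port with an independent Cauchy value does not increase the conditional expectation of $\cQ(f)$.
\end{lemma}

\begin{proof}
Let $v_b=S_{ba}$ for $b\ne a$, where $a$ is the port being closed. We may assume $v\ne0$. By \eqref{close}, $S$ changes by $cvv^T$ with $c=u/(1-S_{aa}u)$. Here $\bE c=0$ and $\bE|c|^2=1/(1-|S_{aa}|^2)=\|v\|^{-2}$. So in expectation the terms $\sum_b|v_b|^2(f_b-f_a)^2$ of $\cQ(f)$ are replaced by
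\[
\frac1{2\|v\|^2}\sum_{b,b'}|v_b|^2|v_{b'}|^2(f_b-f_{b'})^2=\min_t\sum_b|v_b|^2(f_b-t)^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{replace}
Close a set of $n$-cell ports, specified by their locations. Let $\Phi$ be a monotone function of a linear combination of the resulting $|S_{ab}|^2$, with $|\Phi|\le\Phi_0$. Then $\bE\Phi$ changes by at most $C\cN^2\Phi_0e^{-Kn}$ if the true values are replaced by independent Cauchy values.
\end{lemma}

\begin{proof}
Condition on the set of ports and on all edges not interior to the ports being closed. The true values are then independent, each with the law of $\tau$ for a marked cell. Replace them one at a time. By \eqref{close}, as a function of one value, $\Phi$ is a monotone function of a rational function of degree at most two. Its total variation is therefore at most $C\Phi_0$. Integrate by parts.
\end{proof}

\subsection{Screening}

Call a block $B$ \emph{good} if it is $\Lambda$-observable and $B^*$ contains no sealed $n'$-cell. This has probability $1-o(1)$, and blocks at least eight steps apart in some coordinate are independent. Let $\cG_1$ be the event that every path of $k\ge\ell/(2L)$ distinct adjacent blocks contains at least $k/2$ good ones. There are at most $\cN^24^k$ such paths. If half of the blocks on a path are bad, then so are $k/128$ independent ones. Hence $\bP(\cG_1)\ge1-e^{-2L}$ for large $n$.

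\begin{lemma}\label{screen}
Assume $\cG_1$. Let $W=\{t\le|x-x_0|\le t+\ell\}$ be an annulus in the domain such that all ports meeting $W$ are open. Let $y,y'\in V\setminus W$.\\
$(i)$ If $W$ separates $y$ from $y'$, then
\[
|G(y,y')|\le e^{-L}\bigl(\im G(y,y)\,\im G(y',y')\bigr)^{1/2}.
\]
$(ii)$ If both lie inside $W$, and a second network coincides with the first on and inside $W$, then
\[
|G(y,y')-\tilde G(y,y')|\le e^{-L}\bigl(\im G(y,y)\,\im\tilde G(y',y')\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Call $B$ \emph{active} if it is good and $B^*\subset W$. Let $g=G\delta_y$, extended by zero into the ports. For active $B$, observability gives
\begin{equation}\label{local}
|g|\le2\Lambda\max\{|g(y_a)|:a\text{ open},\ y_a\in B^*\}\quad\text{on $B$ and its neighbors.}
\end{equation}
Give cost $1$ to a step between adjacent blocks if one of them is active, and cost $0$ otherwise. Let $\rho(B)$ be the least cost of a path to $B$ from the side of $W$ containing $y$. By $\cG_1$, $\rho\ge T=\ell/(4L)$ on the other side.

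Let $\phi=e^{\theta\rho}$, constant on each block. Taking the imaginary part of $\langle\phi g,Ag\rangle$ gives
\[
\sum_{a\text{ open}}\phi(y_a)|g(y_a)|^2=\im g(y)+\sum_{\{x,x'\}\text{ open}}(\phi(x)-\phi(x'))\im\bigl(\overline{g(x)}g(x')\bigr).
\]
Only edges leaving active blocks contribute to the last sum. By \eqref{local} it is at most $C\theta L\Lambda^2$ times the left side. With $\theta=c/(L\Lambda^2)$, the left side is therefore at most $2\im G(y,y)$.

Let $\chi$ be the indicator function of $\{\rho\le T/2\}$. The edges across which $\chi$ jumps leave active blocks. On them, by \eqref{local},
\[
|g|\le C\Lambda e^{-\theta T/4}(\im G(y,y))^{1/2},\qquad\theta T\ge cL^2/4 .
\]
In case $(i)$ put $\tilde G=G$. In both cases, \eqref{ward} and the analog of \eqref{local} bound $|\tilde G\delta_{y'}|$ on these edges by $2\Lambda(\im\tilde G(y',y'))^{1/2}$. Now apply $\tilde G$ to $\tilde A(\chi g)=\delta_y+[H,\chi]g$ and evaluate at $y'$. There are at most $2\cN^2$ edges, and $\log\cN=O(n)$, so both bounds follow.
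\end{proof}

At an open port $\im G(y,y)\le1$, by \eqref{ward}. So for entries of $S$ the bounds in Lemma~\ref{screen} are at most $2e^{-L}$.

\begin{definition}
For a block $B$, let $\hat S$ be the matrix of the $n$-network, with all ports open, on the square of vertices within $5\ell$ of the closure of $B$. For $\iota=1,2$ put
\[
e_\iota(B)=\tfrac12\sum_{y_a\in B}\ \sum_{|y_b-y_a|\le2\ell}|\hat S_{ab}|^2(y_a-y_b)_\iota^2,\qquad d_\iota(n)=L^{-2}\,\bE e_\iota(B).
\]
The \emph{conductivity} at scale $n$ is $d(n)=d_1(n)+d_2(n)$.
\end{definition}

An \emph{$r$-square} is a translate of $[0,r)^2$ by a vector in $r\Z^2$. The variables $e_\iota(B)$ are identically distributed, bounded by $\ell^3$, and independent at distances beyond $12\ell$. Split them into independent families and use Hoeffding's inequality. With probability at least $1-e^{-2L}$, every $r$-square $Q$ satisfies
\[
\Bigl|\sum_{B\subset Q}e_\iota(B)-d_\iota(n)r^2\Bigr|\le r^2/\ell,\qquad\iota=1,2 .
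\]
Let $\cG$ be the intersection of this event with $\cG_1$. Let $\cQ^Q(f)$ be the part of $\cQ(f)$ in which $y_a\in Q$.

\begin{lemma}\label{energy}
Assume $\cG$. Let $Q$ be an $r$-square whose $6\ell$-neighborhood $Q^+$ lies in the domain and meets only open ports. Let $|f|\le\cN$, with Lipschitz constant $\lambda$ on $Q^+$. Then the pairs with $|y_a-y_b|>2\ell$ contribute at most $e^{-L}$ to $\cQ^Q(f)$, and the others at most $C\lambda^2r^2\ell^2$. If the network coincides on $Q^+$ with the $n$-network, then
\[
\cQ^Q(f)\le\lambda^2\bigl(d(n)+3/\ell\bigr)r^2+e^{-L}.
\]
If in addition $f=\pm x_\iota+{\rm const}$ on $Q^+$, then $\cQ^Q(f)=(d_\iota(n)+O(1/\ell))r^2$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{screen}$(i)$ for the distant pairs, and unitarity for the crude bound on the others. For the last two statements, use Lemma~\ref{screen}$(ii)$ to replace $S$ by $\hat S$ in each block.
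\end{proof}

The lemma holds whatever values have been given to ports away from $Q^+$. We will use this repeatedly.

\section{The Proof of Theorem \ref{box}}

\subsection{The conductivity tends to zero}

This is where the dimension enters, through the fact that a point has zero capacity in the plane.

\begin{proposition}\label{decrease}
For large $n$ we have $d_\iota(n')\le d_\iota(n)+C/\ell$. Moreover, for all $\alpha,\beta>0$ there is $\gamma>0$ such that, for large $n$,
\[
d_\iota(n)\ge\alpha\ \text{ and }\ d(n)\le\beta\quad\Longrightarrow\quad d_\iota(n')\le d_\iota(n)-\gamma .
\]
\end{proposition}

\begin{proof}
Work on the torus with $X(x)=\dist(x_\iota,\cN\Z)$. Consider the mixed network with all ports open. The $r$-squares near a sealed $n'$-cell or near a crease of $X$ form an expected fraction $O(\ell^{-10})$. So Lemma~\ref{energy} gives
\[
\bE\cQ(X)=\cN^2\bigl(d_\iota(n)+O(1/\ell)\bigr).
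\]
Closing all the $n$-cell ports with their true values produces the $n'$-network. There the same lemma, at scale $n'$, gives $\bE\cQ(X)=\cN^2(d_\iota(n')+O(1/\ell))$. By Lemma~\ref{replace} and \eqref{K}, we may use Cauchy values instead. The first assertion now follows from Lemma~\ref{monotone}.

For the second, we close the ports in a convenient order. Let $k$ be a large power of $2$, depending only on $\alpha$ and $\beta$. Tile the torus by squares of side $4k^2r$ on which $X$ is affine. All but an expected fraction $o(1)$ of the tiles contain no sealed $n'$-cell. Fix a configuration in $\cG$ and treat these tiles one after another. It suffices to show that closing some of the ports in one such tile lowers the expectation of $\cQ(X)$ by $c(\alpha,\beta)r^2$. From here on, expectations refer to the Cauchy values in this tile.

Take the center of the tile as the origin, and subtract a constant so that $X(0)=0$. Let $I$ be the set of ports with $|y|\le2r$, and $M$ the set with $kr\le|y|\le2kr$.

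\emph{Step 1.} Close the ports with $2r<|y|<kr$ or $2kr<|y|<k^2r$. Let $\mathcal R$ be the set of all remaining open ports outside $M$, and put
\[
f=\sum_{a\in M,\ b\in\mathcal R}|S_{ab}|^2 .
\]
Then $f=\cQ(h)$, where $h=1$ on $kr\le|y|\le2kr$, $h=0$ for $|y|\le2r$ and for $|y|\ge k^2r$, and $h$ is affine in $\log|y|$ on the two gaps. The slope of $h$ is at most $C/(|y|\log k)$. Apply Lemma~\ref{energy} before closing, and then Lemma~\ref{monotone}. This gives $\bE f\le C(\beta+1)/\log k$. So with probability at least $1/2$ we have $f\le\epsilon$, where $\epsilon$ is as small as we wish once $k$ is large.

Two more facts hold at this stage. By Lemma~\ref{screen}, applied inside $M$, the entries of $S$ between $I$ and $\mathcal R\setminus I$ are at most $2e^{-L}$. By Lemma~\ref{energy}, applied to a central $r$-square,
\[
\cQ_I:=\tfrac12\sum_{a,b\in I}|S_{ab}|^2(X_a-X_b)^2\ge(\alpha-o(1))r^2 .
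\]

\emph{Step 2.} Now close $M$. Let $\varphi=X1_I$, and regard $X$ and $\varphi$ as diagonal matrices on $\mathcal R$. With $S(u)$ as in \eqref{close} and $\adj$ the adjugate matrix, put
\[
F(u)=\tr\bigl(\varphi\,\adj(S(u))\,X\,S(u)\bigr)-\det S(u)\,\tr(\varphi X).
\]
This is a bounded analytic function on the polydisc. For unimodular phases $S(u)$ is unitary and symmetric, so
\[
|F(u)|=\bigl|\tr\varphi\bigl(S(u)^*XS(u)-X\bigr)\bigr|=|\cQ(X,\varphi)| .
\]
By the mean value property, the average of $|\cQ(X,\varphi)|$ over the phases is at least $|F(0)|$.

Suppose $f\le\epsilon$, and write $S_0=S(0)=S_{\mathcal{RR}}$. Since $\tr(1-S_0^*S_0)=f$, we have $|\det S_0|^2\ge1-\epsilon$. Also $S_0^{-1}-S_0^*=(1-S_0^*S_0)S_0^{-1}$ has trace norm at most $2\epsilon$. By the first fact in Step 1, $\|XS_0\varphi\|\le5r^2$. Therefore
\[
\frac{F(0)}{\det S_0}=\tr\varphi(S_0^*XS_0-X)+O(\epsilon r^2)=-\cQ_I+O(\epsilon r^2).
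\]
For the last equality, note that the columns of $S$ indexed by $I$ have total squared mass at most $f$ in $M$, and negligible mass in $\mathcal R\setminus I$. For small $\epsilon$ we get $|F(0)|\ge\alpha r^2/2$. Hence, after Step 2,
\[
\bE|\cQ(X,\varphi)|\ge\alpha r^2/4 .
\]
On the open ports, $\varphi$ agrees with a $C$-Lipschitz function supported in $|y|\le3r$. So Lemmas~\ref{energy} and~\ref{monotone} also give $\bE\cQ(\varphi)\le C(\beta+1)r^2$.

\emph{Step 3.} Let $s=\pm s_0$, with sign opposite to that of $\cQ(X,\varphi)$. Close $I$, and apply Lemma~\ref{monotone} to $X+s\varphi$. This function equals $X$ on the ports that stay open. So the three steps together change the expectation of $\cQ(X)$ by at most
\[
-s_0\alpha r^2/2+Cs_0^2(\beta+1)r^2 .
\]
A small $s_0=s_0(\alpha,\beta)>0$ completes the proof.
\end{proof}

\begin{corollary}\label{zero}
For large $n_0$, $d(\kappa^jn_0)\to0$ as $j\to\infty$.
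\end{corollary}

\begin{proof}
The errors $C/\ell$ are summable along this sequence, so each $d_\iota$ converges. The second part of Proposition~\ref{decrease} rules out a positive limit.
\end{proof}

\subsection{From small conductivity to decay}

We need a standard consequence of Kolmogorov's inequality; compare \cite[Lemma 3.1]{AENSS} and \cite{OAI}.

\begin{lemma}\label{weak}
For a contraction $T$ and matrices $U,U'$ of any compatible sizes,
\[
\int_0^{2\pi}\|U(1-e^{i\theta}T)^{-1}U'\|_\HS^{1/2}\,d\theta\le C\bigl(\|U\|_\HS\|U'\|_\HS\bigr)^{1/2}
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
The function $\langle v,(1-zT)^{-1}v\rangle$ has nonnegative real part in the disc, and equals $\|v\|^2$ at $0$. So the square root of its modulus has integral at most $C\|v\|$ over the circle. By polarization and scaling,
\[
\int_0^{2\pi}|\langle v,(1-e^{i\theta}T)^{-1}v'\rangle|^{1/2}d\theta\le C(\|v\|\|v'\|)^{1/2}.
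\]
Take $v=U^*\xi$ and $v'=U'\xi'$, with $\xi,\xi'$ independent standard Gaussian vectors, and average. By the Paley--Zygmund inequality, $\bE|\langle\xi,Y\xi'\rangle|^{1/2}\ge c\|Y\|_\HS^{1/2}$ for every matrix $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{box}]
By Corollary~\ref{zero} there are arbitrarily large $n$ for which $\epsilon=d(n)+4/\ell$ is as small as we wish. Let $R=r^2$ and $t=7R\le\cN$. We use the $n$-network on $\Omega=\{|y|\le3R\}$.

\emph{Step 1: transmission between ports.} Fix a configuration in $\cG$. Let $r_i=4^ir$, and let $M_0$ be the set of ports with $|y|\le2r$. In \emph{state $i$}, the ports with $2r<|y|<r_i$ are closed with Cauchy values and the others are open. In this state put
\[
f_i=\sum_{a\in M_0,\ |y_b|\ge r_i}|S_{ab}|^2=\cQ(1_{M_0}).
\]
We claim that, as long as $r_{i+1}\le R$,
\begin{equation}\label{step}
\bE f_{i+1}^{1/4}\le C\epsilon^{1/4}\,\bE f_i^{1/4}+e^{-L/4}
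\end{equation}
with an absolute $C$.

Start in state $i\ge1$. Let $M$ be the set of ports with $r_i\le|y|\le2r_i$, and $O$ the set with $|y|\ge r_{i+1}$. First close the ports between $M$ and $O$. Let $f'=\cQ(1_{M_0})$ and $f''=\cQ(1_O)$ be the resulting energies. By Lemma~\ref{monotone}, the conditional expectation of $f'$ is at most $f_i$.

That of $f''$ is at most $C\epsilon$. To see this, use the function that is $0$ for $|y|\le2r_i$, is $1$ for $|y|\ge r_{i+1}$, and is affine in $|y|$ in between. Its energy in state $i$ is at most $C\epsilon$. Indeed, Lemma~\ref{energy} handles the pairs with one port within $r$ of this annulus, and Lemma~\ref{screen} the remaining pairs.

Now close $M$. By \eqref{close}, the block of $S$ from $M_0$ to $O$ becomes
\[
S_{OM_0}+S_{OM}\,u\,(1-S_{MM}u)^{-1}S_{MM_0}.
\]
The entries of the first term are at most $2e^{-L}$, by Lemma~\ref{screen}. The law of $u$ is invariant under a common rotation. So by Lemma~\ref{weak}, the square root of the Hilbert--Schmidt norm of the second term has mean at most $C(f'f'')^{1/4}$. H\"older's inequality now gives \eqref{step}.

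We have $f_1\le\cN^2$ and more precisely $f_1\le|M_0|\le t$. The radius $r_k=R$ is reached at $k=\log_4r$. So if $\epsilon$ is below an absolute constant and $n$ is large, \eqref{step} gives $\bE f_k^{1/4}\le t^{-180}$. By Markov's inequality, Lemma~\ref{replace} and \eqref{K}, with the \emph{true} values in place of the Cauchy ones we have
\begin{equation}\label{flux}
\bP(f_k>t^{-600})\le t^{-25}.
\end{equation}

\emph{Step 2: restoring the open ports.} Let $G$ be the resolvent of this last network, and let $G_0=(H_\Omega-E)^{-1}$. By \eqref{weg} with $P=23$, the norm of $G_0$ and all the true values $|\tau_a|$ are at most $t^{29}$, except with probability $2t^{-21}$. Assume these bounds, $\cG$, and $f_k\le t^{-600}$.

With $D=\sum_{a\text{ open}}(\tau_a+i)\delta_{y_a}$, on $V$ we have $G-G_0=GDG_0=G_0DG$. Hence
\[
G=G_0+G_0DG_0+G_0DGDG_0 .
\]
The entries of $G$ between open ports are at most $1$, so $\|G\|\le t^{120}$.

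Let $\mathcal X$ consist of $0$ and the bases of $M_0$. Let $\mathcal Y$ consist of the boundary of $\Omega$ and the bases of the other open ports. All entries of $G$ between $\mathcal X$ and $\mathcal Y$ are at most $t^{-300}$. For two bases this is the bound on $f_k$. In the other cases it follows from Lemma~\ref{screen}, with an annulus of inner radius $\ell$ or $2R$.

Restrict all matrices to $\mathcal X\cup\mathcal Y$, which supports $D$, and let $\Pi$ be the projection onto $\mathcal X$. Since $\Pi$ commutes with $D$,
\[
[\Pi,G_0]=(1-G_0D)\,[\Pi,G]\,(1-DG_0).
\]
So $|G_0(0,y)|\le t^{-150}$ for all $y$ on the boundary of $\Omega$. It follows that $0$ is $(R_0,R_0^{-100})$-regular with $R_0=3R+1$. The total probability of the exceptional events is less than $R_0^{-20}$.
\end{proof}

\end{document}
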